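# Deterministic identity testing through three layers of unbounded products

Claude

*Autonomous unpublished manuscript*

## Abstract

Dutta, Dwivedi and Saxena (CCC 2021) gave a quasipolynomial-time blackbox identity test for $\Sigma^{[k]}\Pi\Sigma\Pi^{[\delta]}$ circuits, and asked for a polynomial-time one when $k$ and $\delta$ are constants. Later work has settled the case $k=3$ and the case $\delta=2$. These circuits have a single layer of product gates of unbounded fanin.

We give a polynomial-time blackbox test, in characteristic zero, for the depth-8 circuits
$$\Sigma^{[2]}\Pi\,\Sigma^{[k]}\Pi\,\Sigma^{[k]}\Pi\,\Sigma\Pi^{[\delta]},$$
which have *three* such layers. The class contains the depth-4 model and its depth-6 analogue for all constants $k,\delta$. More generally, the Shpilka–Volkovich generator with a constant seed length preserves every multiplicative relation among any number of such depth-6 circuits. The proof needs no rank bound. It rests on a Lefschetz theorem for the complement of arbitrarily many hypersurfaces computed by depth-4 circuits.

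## 1 Introduction: PIT beyond depth four

Polynomial Identity Testing (PIT) asks whether an algebraic circuit computes the zero polynomial. A *blackbox* algorithm may only evaluate the circuit. A deterministic one therefore amounts to a *hitting set*: a set of points containing a non-root of every nonzero polynomial in the class. Small hitting sets for general depth-4 circuits would nearly derandomize PIT altogether [AV08]. For this reason, much of the work on the problem bounds the fanin of some addition gates.

The main difficulty that remains is the product gate of unbounded fanin. It lets the degree grow, and it brings together arbitrarily many factors whose zero sets can meet in complicated ways. One layer of such gates gives the models $\Sigma^{[k]}\Pi\Sigma$ and $\Sigma^{[k]}\Pi\Sigma\Pi^{[\delta]}$. The latter computes $\sum_{i\le k}\prod_j g_{ij}$ with $\deg g_{ij}\le\delta$. This paper shows how to pass through three nested layers.

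### 1.1 Main results: A topological route to depth eight

Fix $k,\delta\ge1$ and a field $\mathbb F$ of characteristic zero. For a class $\mathcal C\subseteq\mathbb F[x_1,\dots,x_n]$, let $\Pi\mathcal C$ be the set of finite products of its members. Define the following classes.

- $\mathcal C_0$ consists of the polynomials of degree at most $\delta$.
- $\mathcal C_{j+1}$ consists of the polynomials $\phi(T_1,\dots,T_r)$, where $\phi$ is any polynomial, $T_i\in\Pi\mathcal C_j$, and $\operatorname{trdeg}(T_1,\dots,T_r)\le k$.

Taking $\phi$ to be a sum of $k$ variables shows that $\mathcal C_1$ contains $\Sigma^{[k]}\Pi\Sigma\Pi^{[\delta]}$, and that $\mathcal C_2$ contains $\Sigma^{[k]}\Pi\Sigma^{[k]}\Pi\Sigma\Pi^{[\delta]}$. Put
$$c_k=(2k+1)(6k+5)+1,\qquad m=(c_k+1)\,\delta^{2^{c_k}}.\tag{1}$$

**Theorem 1.1 (Blackbox depth-8 PIT).** *There is an explicit hitting set of size $(nd+1)^{2m}$ for the $n$-variate polynomials of degree at most $d$ of the form $P-P'$ with $P,P'\in\Pi\mathcal C_2$. In particular, $\Sigma^{[2]}\Pi\Sigma^{[k]}\Pi\Sigma^{[k]}\Pi\Sigma\Pi^{[\delta]}$ circuits have a deterministic polynomial-time blackbox PIT for all constants $k,\delta$.*

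**Remarks.**

1. Taking $P'=0$ covers $\mathcal C_1$ and $\mathcal C_2$. In characteristic zero, this answers the third open question of [DDS21].
2. For linear forms at the bottom ($\delta=1$), the size is $(nd)^{O(k^2)}$. For $\delta\ge2$ the exponent is a very large constant.
3. The lifting theorem of Kaplan, Shpilka and Tal [KST26] takes as input a hitting set for differences of two members of a class. With Theorem 1.1, it gives hitting sets of size $\mathrm{poly}(n,d,e)$ for $\sum_{i\le r}\alpha_iP_i^{\,e}$. Here $P_i\in\Pi\mathcal C_2$ have degree at most $d$, $e+1\ge(r-1)^2$, and $r$ need not be constant.
4. The fanin of the topmost sum is two. We do not reach arbitrary constant top fanin at depth 8, nor arbitrary constant depth. Section 6 identifies the missing step.

Theorem 1.1 follows from a stronger statement. Let $\mathcal G_m:\mathbb F^{2m}\to\mathbb F^n$ be the Shpilka–Volkovich generator, recalled in Section 2.

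**Theorem 1.2 (Multiplicative relations).** *Let $G_1,\dots,G_t\in\mathcal C_2$ be nonzero. Then every $G_\beta\circ\mathcal G_m$ is nonzero. Moreover, for all $e\in\mathbb Z^t$ and $\lambda\in\mathbb F$,*
$$\prod_\beta (G_\beta\circ\mathcal G_m)^{e_\beta}=\lambda\iff\prod_\beta G_\beta^{e_\beta}=\lambda .$$

The seed length does not depend on $t$, on the exponents, or on the size of the circuits. The main ingredient is the following theorem. A *leaf* of a member of $\mathcal C_1$ is one of the nonzero polynomials of degree at most $\delta$ in its representation.

**Theorem 1.3 (Lefschetz theorem for depth 4).** *Let $H_1,\dots,H_t\in\mathcal C_1$ be nonzero polynomials over $\mathbb C$. Let $M\subseteq\mathbb C^n$ be the set where no $H_\alpha$ and no leaf vanishes. Given $R\ge0$, put $c=(2k+1)(2R+3)+1$ and $b=\delta^{2^c}$. Then the image of $\mathcal G_{(c+1)b}$ contains an affine subspace $U$ such that*
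$$H^j(M,\mathbb Q)\to H^j(M\cap U,\mathbb Q)$$
*is an isomorphism for all $j\le R$.*

For a *generic* subspace this is the classical theorem of Zariski and Hamm–Lê [HL73]. The point here is that $U$ lies in the image of one fixed map with constant seed length, whatever the number and degrees of the $H_\alpha$.

### 1.2 Prior works on related models

For $\Sigma^{[k]}\Pi\Sigma$, polynomial-size hitting sets are due to Saxena and Seshadhri [SS12]. The Jacobian method [BMS13, ASSS16] extends them to products of linear forms of bounded transcendence degree. At depth 4, the polynomial-time results come from non-linear Sylvester–Gallai theorems and from commutative algebra. For general constant-depth circuits, subexponential bounds follow from [LST21]. The table lists the closest results.

| Model | Blackbox time | Reference |
|---|---|---|
| $\Sigma^{[k]}\Pi\Sigma$ | polynomial | [SS12] |
| $\Sigma^{[k]}\Pi\Sigma\Pi^{[\delta]}$, size $s$ | $s^{O(\delta^2k\log s)}$ | [DDS21] |
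| $\Sigma^{[3]}\Pi\Sigma\Pi^{[2]}$ | polynomial | [PS21] |
| $\Sigma^{[3]}\Pi\Sigma\Pi^{[\delta]}$ | polynomial | [GOS25]; also [GW25, Guo26] |
| $\Sigma^{[k]}\Pi\Sigma\Pi^{[2]}$ | polynomial | [GOSSS26] |
| $\Sigma^{[2]}\Pi\Sigma^{[k]}\Pi\Sigma^{[k]}\Pi\Sigma\Pi^{[\delta]}$ | polynomial | This work |

Guo [Guo21] used explicit subspaces that meet low-degree varieties properly to test a subclass of depth-4 circuits. Our use of subspaces is in the same spirit.

**Limitations of known techniques.** Top fanin two is usually handled by factoring the two products and matching the factors, as in [SSS13]. At our depth this runs into a much harder problem. Let $T_1,\dots,T_s$ be products of linear forms, and let $y$ be a new variable. Then
$$G=\prod_{i\le s}(1+yT_i)-1=y\sum_{i\le s} T_i+y^2(\cdots)$$
lies in $\mathcal C_2$ with $k=2$ and $\delta=1$. Deciding whether $y^2$ divides $G$ is PIT for depth-3 circuits of *unbounded* top fanin. So we cannot expect to show that a generator preserves the multiplicities of factors. We need invariants that survive when those multiplicities change.

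### 1.3 Techniques and motivation

As in [DDS21], the logarithmic derivative turns products into sums. We treat $\operatorname{dlog}T=dT/T$ as a cohomology class on the open set where the factors of $T$ do not vanish. An identity that appears only after restricting to a subspace $U$ then becomes a class that dies on $U$. The proof climbs the circuit in three steps.

**The leaves (Section 3).** Iterated subresultants have bounded degree, so the generator avoids their zeros. This gives a Lefschetz theorem for the complement of the leaves, with coefficients in every local system.

**The first layer (Section 4).** Products of leaves define a map to a torus. A Fourier-type inversion on the torus lets us remove boundedly many depth-4 hypersurfaces. A Helly-type lemma, proved with weights, passes from boundedly many hypersurfaces to arbitrarily many.

**The last two layers (Section 5).** Two depth-6 polynomials may acquire a common factor on $U$. We show that the relevant factors lift canonically to *linear combinations* of hypersurfaces in $\mathbb C^n$. Allowing linear combinations absorbs the changes of multiplicity.

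## 2 Preliminaries

### 2.1 Notations and definitions

- **Field.** The constants of finitely many circuits generate a subfield of $\mathbb F$ that embeds in $\mathbb C$. The generator is defined over $\mathbb Q$. So we assume $\mathbb F=\mathbb C$.
- **Generator** [SV15]. Let $L_1,\dots,L_n$ be the Lagrange basis for the nodes $1,\dots,n$. Then $\mathcal G_m(\boldsymbol y,\boldsymbol z)=\big(\sum_{a\le m}y_aL_i(z_a)\big)_{i\in[n]}$.
- **Sheaves.** Complexes of sheaves are bounded and algebraically constructible, in the complex topology. A complex is *lisse* on a set if its cohomology sheaves are locally constant there. Perverse cohomology is written ${}^pH^j$.
- **Divisors.** A divisor on a variety is a finite $\mathbb C$-linear combination of irreducible hypersurfaces, called its *components*. The zero set of $G$ is $V(G)$. A *unit* is a regular function without zeros.

### 2.2 Basic tools

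**Lemma 2.1.** *Given finitely many nonzero polynomials of degree at most $b$, some point of $\operatorname{Im}\mathcal G_b$ is a non-root of all of them. If $v_0,\dots,v_c\in\operatorname{Im}\mathcal G_b$, then $v_0+\operatorname{span}(v_1,\dots,v_c)\subseteq\operatorname{Im}\mathcal G_{(c+1)b}$.*

*Proof.* The image of $\mathcal G_b$ contains every vector with at most $b$ nonzero coordinates. A nonzero polynomial of degree at most $b$ has a monomial in at most $b$ variables, so its composition with $\mathcal G_b$ is nonzero. The product of these compositions is also nonzero. The second statement follows from linearity in $\boldsymbol y$. ∎

The next three facts are standard.

**Fact 2.2 (Perverse sheaves** [BBD82, Dim04]**).**

(a) The functor $Rf_*$ is right t-exact if $f$ is affine, and left t-exact if $f$ is an open immersion. A perverse sheaf on an $e$-dimensional variety has no stalk cohomology or global cohomology below degree $-e$. On a smooth variety, subquotients and extensions of lisse perverse sheaves are lisse.

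(b) Let $\pi$ be a linear surjection with one-dimensional kernel, and let $P$ be perverse. Then ${}^pH^jR\pi_*P=0$ for $j<-1$, and $\pi^*({}^pH^{-1}R\pi_*P)[1]$ is a perverse subsheaf of $P$ [BBD82, §4.2].

(c) In cartesian squares, $i^!$ commutes with $Rf_*$ and $i^*$ commutes with $Rf_!$. If $i$ embeds a smooth subvariety of codimension $e$ in a smooth variety, then $i^!=i^*[-2e]$ on lisse complexes.

(d) The Euler characteristic of a perverse sheaf on $\mathbb C^*$ is the total dimension of its vanishing cycles. It is unchanged by tensoring with a rank-one local system, and it is zero only if the sheaf is lisse.

**Fact 2.3 (Weights and logarithmic forms** [Del71, Sai90]**).** Let $Y$ be a smooth variety.

(a) The group $H^j(Y)$ has weights in $[j,2j]$. For closed $Z\subseteq Y$, the group $H^j_Z(Y)$ has weights at least $j$. The long exact sequences for pairs and for supports are sequences of mixed Hodge structures. The functor $W_w$, the part of weight at most $w$, is exact.

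(b) Let $A^j(Y)$ be the space of regular $j$-forms on $Y$ with logarithmic poles along the boundary of a normal crossing compactification. These forms are closed, and they inject into $H^j(Y,\mathbb C)$ with image $F^jH^j$. Hence a morphism that induces an isomorphism on $H^j$ induces one on $A^j$.

Logarithmic poles can be tested at the generic points of the boundary divisors. So a form built by sums and wedges from $A^*(Y)$ and from dlog's of rational functions lies in $A^*(Y)$ as soon as it is regular on $Y$. If $p$ is a reduced equation of $D$ and $\tau$ is regular, then $\operatorname{dlog}p\wedge\tau$ is regular along $D$ exactly when $\tau|_D=0$.

**Fact 2.4.** A closed rational 1-form on $\mathbb C^n$ equals $\sum_D c_D\operatorname{dlog}p_D+dg$. Here $D=V(p_D)$ ranges over its irreducible polar hypersurfaces, $c_D\in\mathbb C$, and $g$ is regular off these hypersurfaces.

This is the algebraic de Rham theorem, since the forms $\operatorname{dlog}p_D$ span $H^1$ of the complement.

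## 3 A Lefschetz theorem for the leaves

**Proposition 3.1.** *Let $M_0\subseteq\mathbb C^n$ be the complement of the zero sets of finitely many nonzero polynomials of degree at most $\delta$. Let $c\ge1$ and $b=\delta^{2^c}$. There is an affine subspace $U\subseteq\operatorname{Im}\mathcal G_{(c+1)b}$ such that*
$$H^j(M_0,M_0\cap U;\mathcal L)=0\qquad(j<c)$$
*for every local system $\mathcal L$ of finite rank on $M_0$.*

The proof combines the projection sets of Collins [Col75] with the perverse-sheaf approach to Lefschetz theorems.

*Proof.* If $n\le c$, take $U=\mathbb C^n$. Assume $n>c$.

**Choosing the subspace.** We construct quotients $V_i=\mathbb C^n/\operatorname{span}(v_1,\dots,v_i)$, together with finite sets $\mathcal P_i$ of nonconstant polynomials on $V_i$ of degree at most $\delta^{2^i}$. Every $\mathcal P_i$ includes some linear function, so that it is nonempty. The set $\mathcal P_0$ also includes the given nonconstant polynomials.

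Given $\mathcal P_i$ with $i<c$, use Lemma 2.1 to choose $v_{i+1}\in\operatorname{Im}\mathcal G_b$ at which the top-degree forms of all members of $\mathcal P_i$ are nonzero. Write $V_i=V_{i+1}\oplus\mathbb Cv_{i+1}$, with last coordinate $y$. Up to a scalar, each $g\in\mathcal P_i$ is monic in $y$, and $\deg_yg=\deg g$.

Put into $\mathcal P_{i+1}$ the nonconstant principal subresultant coefficients in $y$ of all pairs $(g,g')$ and $(g,\partial_yg)$ with $g,g'\in\mathcal P_i$. For a pair of degrees $a$ and $a'$, these coefficients have degree at most $aa'$. This maintains the degree bound.

Finally, choose $v_0\in\operatorname{Im}\mathcal G_b$ at which no member of $\mathcal P_c$ vanishes. Set $U=v_0+\operatorname{span}(v_1,\dots,v_c)$.

A *cell* of $V_i$ is the set of points at which a prescribed subset of $\mathcal P_i$ vanishes and the other members do not. Let $O_i$ be the open cell, where no member vanishes. Let $p_i:M_0\to V_i$ and $\pi:V_i\to V_{i+1}$ be the projections, and put $K_i=Rp_{i*}\mathcal L[n]$.

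**Claim 3.2.** *$K_i$ is lisse on $O_i$.*

By Verdier duality it suffices to prove that $Rp_{i!}\mathcal L^\vee$ is lisse on every cell. This is clear for $i=0$.

Over a cell $B\subseteq V_{i+1}$, the degrees of $\gcd(g,\partial_yg)$ and $\gcd(g,g')$ are constant. So, locally on $B$, the distinct roots of each $g$ are continuous functions with constant multiplicities. Two roots of $g$ and $g'$ that coincide at a point coincide nearby, since otherwise the degree of the gcd would drop.

Thus the union of all roots is a finite covering of $B$, and each local sheet lies in one cell of $V_i$. Its complement in $\pi^{-1}(B)$ is a locally trivial bundle of punctured lines, contained in $O_i$. By base change, $R\pi_!$ takes a complex that is lisse on the cells of $V_i$ to one that is lisse on $B$. The claim follows by induction.

**Claim 3.3.** *${}^pH^jK_i$ is zero for $j>0$, and is lisse on all of $V_i$ for $j<0$.*

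The first part holds because $p_i$ is affine. The second part holds for $i=0$ because $K_0$ is perverse.

Assume the second part for $i$, and let $P={}^pH^0K_i$. The truncation ${}^p\tau_{<0}K_i$ has constant cohomology sheaves, so its direct image under $\pi$ does too. The only negative perverse cohomology of $R\pi_*P$ is $Q={}^pH^{-1}R\pi_*P$. By Fact 2.2(b) and Claim 3.2, $\pi^*Q$ is lisse on $O_i$.

The map $O_i\to V_{i+1}$ is smooth. It is surjective because the members of $\mathcal P_i$ are monic in $y$. Hence $Q$ is lisse. The long exact sequence of perverse cohomology now gives the claim for $i+1$.

**Finishing the proof.** Let $a\in O_c$ be the image of $v_0$. The complex $K_c$ is lisse near $a$, and $p_c$ is smooth. By Fact 2.2(c), the map $R\Gamma(V_c,K_c)\to(K_c)_a$ is therefore the restriction
$$R\Gamma(M_0,\mathcal L)[n]\to R\Gamma(M_0\cap U,\mathcal L)[n].$$
For ${}^p\tau_{<0}K_c$ the corresponding map is an isomorphism, because $V_c$ is contractible. For ${}^pH^0K_c$, both sides vanish below degree $-(n-c)$. So restriction is an isomorphism on $H^j$ for $j<c$. The sequence of the pair completes the proof. ∎

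## 4 A Lefschetz theorem for depth-4 circuits

### 4.1 Boundedly many hypersurfaces

Write $\mathbb T^r=(\mathbb C^*)^r$. The next lemma is a form of the exactness of the Mellin transform, due to Gabber and Loeser [GL96]; see also [LMW18]. We include a direct proof of what we need.

**Lemma 4.1 (Inversion on a torus).** *Let $C$ be a complex on $\mathbb T^r$ whose support has dimension at most $\rho$. Suppose that $H^j(\mathbb T^r,C\otimes\mathcal L)=0$ for all $j<c$ and all rank-one local systems $\mathcal L$. Then $H^j(O,C)=0$ for every Zariski open set $O$ and all $j<c-2\rho$.*

*Proof.* We first show that $H^j(i_a^!C)=0$ for all points $a$ and all $j<c$.

Let $r=1$, and put $P^j={}^pH^jC$. The cohomology of $P^j\otimes\mathcal L$ lies in degrees $-1$ and $0$. A nonzero class in degree $-1$ forces $P^j\otimes\mathcal L$ to have a monodromy invariant near $0$, which happens for only finitely many $\mathcal L$.

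For general $\mathcal L$, the dimension of $H^j(C\otimes\mathcal L)$ is thus the Euler characteristic of $P^j$. By Fact 2.2(d), $P^j$ is lisse for $j<c$.

Suppose that the least $j$ with $P^j\ne0$ is smaller than $c$. The monodromy of $P^j$ has an eigenvector, so $H^{-1}(P^j\otimes\mathcal L)\neq0$ for some $\mathcal L$. This group injects into $H^{j-1}(C\otimes\mathcal L)$, a contradiction. Hence $P^j=0$ for $j<c$, which gives the assertion for $r=1$.

For $r>1$, let $p$ be the last coordinate, and let $\mathcal L'$ be a rank-one local system pulled back from the other coordinates. The complex $Rp_*(C\otimes\mathcal L')$ satisfies the hypothesis on $\mathbb C^*$. Let $i$ embed a fibre of $p$. By the case $r=1$ and base change,
$$H^j(\mathbb T^{r-1},i^!C\otimes\mathcal L')=0\qquad(j<c).$$
So $i^!C$ satisfies the hypothesis on $\mathbb T^{r-1}$, and induction applies.

Now stratify the support of $C$ by smooth strata $S$ on which $i_S^!C$ is lisse. For $a\in S$ we have $i_a^!C=(i_S^!C)_a[-2\dim S]$. Hence $i_S^!C$ has no cohomology sheaves below degree $c-2\rho$. The lemma follows, because $R\Gamma(O,C)$ is an iterated extension of the complexes $R\Gamma(O\cap S,i_S^!C)$. ∎

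### 4.2 From boundedly many to arbitrarily many

Let $Y$ be a smooth variety and $Y'\subseteq Y$ a smooth closed subvariety. Let $D_1,\dots,D_t\subseteq Y$ be closed subsets. For $I\subseteq[t]$, put
$$Y_I=Y\setminus\bigcup_{\alpha\in I}D_\alpha,\qquad h^j(I)=H^j(Y_I,\,Y_I\cap Y';\mathbb Q).$$

**Lemma 4.2 (Helly property).** *Suppose that $h^j(I)=0$ whenever $j\le w+1$ and $|I|\le w+1$. Then $h^j(I)=0$ for every $I$ and every $j\le w/2$.*

*Proof.* By Fact 2.3(a), $h^j(I)$ has weights in $[j-1,2j]$. So it suffices to prove that $W_wh^j(I)=0$ for all $j$ and $I$. For $|I|\le w+1$ this follows from the hypothesis and the lower bound on the weights.

Suppose that it fails, and choose a minimal $I$ for which it does. Then $|I|\ge w+2$.

For disjoint sets $I'$ and $J$, let $h^j(I';J)$ be the cohomology of the pair $(Y_{I'},Y_{I'}\cap Y')$ with supports in $\bigcap_{\alpha\in J}D_\alpha$. Thus $h^j(I';\emptyset)=h^j(I')$. By Fact 2.3(a), $h^j(I';J)$ has weights at least $j-1$. For $\alpha\notin I'\cup J$ there is an exact sequence
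$$\cdots\to h^j(I';J)\to h^j(I'\cup\alpha;J)\to h^{j+1}(I';J\cup\alpha)\to h^{j+1}(I';J)\to\cdots .$$

By minimality and induction on $|J|$, we have $W_wh^*(I';J)=0$ whenever $I'\cup J\subsetneq I$. Hence, when $I'\cup J\cup\alpha=I$, the middle arrow is an isomorphism on $W_w$. Moving the elements of $I$ across one at a time gives
$$W_wh^j(I)\cong W_wh^{j+|I|}(\emptyset;I).$$
The group $h^{j+|I|}(\emptyset;I)$ has weights at least $j+|I|-1>w$. So $W_wh^j(I)=0$ for all $j$, a contradiction. ∎

### 4.3 Proof of Theorem 1.3

Write $H_\alpha=\phi_\alpha(T_{\alpha1},T_{\alpha2},\dots)$, omitting any product that is zero. Let $M_0$ be the complement of the leaves, so that every $T_{\alpha i}$ is a unit on $M_0$. Take $U$ from Proposition 3.1. Put $w=2R+2$, so that $c=(2k+1)(w+1)+1$.

We apply Lemma 4.2 with $Y=M_0$, $Y'=M_0\cap U$ and $D_\alpha=V(H_\alpha)\cap M_0$. Let $|I|\le w+1$. The products $T_{\alpha i}$ with $\alpha\in I$ define a morphism $\Phi:M_0\to\mathbb T^r$ whose image has dimension at most $k(w+1)$.

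Let $\iota:M_0\setminus U\to M_0$ be the inclusion, and put $C=R\Phi_*\iota_!\mathbb C$. For an open set $O\subseteq\mathbb T^r$ and a local system $\mathcal L$,
$$H^j(O,C\otimes\mathcal L)=H^j(\Phi^{-1}O,\ \Phi^{-1}O\cap U;\ \Phi^*\mathcal L).$$
By Proposition 3.1, $C$ satisfies the hypothesis of Lemma 4.1. Take $O=\{\prod_{\alpha\in I}\phi_\alpha\neq0\}$. We get $h^j(I)=0$ for
$$j<c-2k(w+1)=w+2.$$

Lemma 4.2 now gives $H^j(M,M\cap U)=0$ for $j\le R+1$. The sequence of the pair proves the theorem. ∎

## 5 Blackbox PIT for depth-8 circuits

Let $G_1,\dots,G_t\in\mathcal C_2$ be nonzero, and omit all zero products from their representations. Apply Theorem 1.3, with $R=3k+1$, to all the members of $\mathcal C_1$ that occur as factors. We obtain an open set $M$ and an affine subspace $U\subseteq\operatorname{Im}\mathcal G_m$, with $m$ as in (1).

Put $N=M\cap U$. It is nonempty, by the case $j=0$ of Theorem 1.3. Each $G_\beta$ is a polynomial in a tuple of units on $M$ of transcendence degree at most $k$. By Fact 2.3(b),
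$$A^j(M)\xrightarrow{\ \sim\ }A^j(N)\qquad\text{for } j\le3k+1.\tag{2}$$
This is all that we use from now on.

If $E=\sum e_DD$ is a divisor on $M$ and no component contains $N$, define $E|_N=\sum e_D\operatorname{div}_N(p_D|_N)$. Here $p_D$ is an irreducible polynomial defining $D$.

### 5.1 Lifting divisors

Fix a tuple of units $\Phi:M\to\mathbb T^r$. Let $Z=\overline{\Phi(M)}$, and assume that $\rho=\dim Z\le3k$.

Choose a homomorphism $\mathbb T^r\to\mathbb T^\rho$ that is finite on $Z$. To see that one exists, take a nonzero Laurent polynomial vanishing on $Z$ and substitute $x_i\mapsto x_ix_r^{a^i}$ for $i<r$, with $a$ large. Both extreme coefficients in $x_r$ become monomials, so forgetting $x_r$ is finite on $Z$. Repeat until the image is the whole torus.

Let $u_1,\dots,u_\rho$ be the resulting algebraically independent units on $M$. Write
$$\tau_i=\operatorname{dlog}u_i,\qquad \tau_S=\bigwedge_{i\in S}\tau_i,\qquad \omega=\tau_{[\rho]}.$$
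By the Jacobian criterion, $\omega\ne0$. By (2), $\omega|_N\ne0$. So the $u_i$ remain algebraically independent on $N$, and
$$\Phi(N)\text{ is dense in }Z.\tag{3}$$

For an irreducible hypersurface $D$ of $M$ or of $N$, put $\operatorname{rk}D=\dim\overline{\Phi(D)}$. By finiteness and the Jacobian criterion, $\operatorname{rk}D<e$ holds exactly when $\tau_S|_D=0$ for all $S$ of size $e$. By (3), a hypersurface of $M$ of rank less than $\rho$ does not contain $N$.

Let $\mathcal O$ be the local ring of $M$ at the generic point of $N$. Since $\omega|_N\neq0$, we can complete $\tau_1,\dots,\tau_\rho$ to an $\mathcal O$-basis of the 1-forms. Fix such a basis.

**Lemma 5.1.** *Let $\psi=\sum_{|S|=j}g_S\tau_S$ with $g_S\in\mathcal O$. If $d\psi=0$ and $\psi|_N=0$, then $\psi=0$.*

*Proof.* Wedging $d\psi=0$ with $\tau_{[\rho]\setminus S}$ gives $dg_S\wedge\omega=0$. So $g_S$ is algebraic over $\mathbb C(u_1,\dots,u_\rho)$. The forms $\tau_S|_N$ are linearly independent over $\mathbb C(N)$, so $g_S|_N=0$.

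If $g_S\ne0$, the constant term of its minimal polynomial is a nonzero element of $\mathbb C(u_1,\dots,u_\rho)$ that vanishes on $N$. This contradicts (3). ∎

**Lemma 5.2 (Uniqueness).** *Let $E$ be a divisor on $M$ whose components have rank less than $\rho$. If $E|_N=0$, then $E=0$.*

*Proof.* Let $E=\sum e_DD$ and $\theta_E=\sum e_D\operatorname{dlog}p_D$. The form $\theta_E|_N$ has no poles on $N$, so it lies in $A^1(N)$. Let $\theta_0\in A^1(M)$ be its lift under (2). Put $\theta=\theta_E-\theta_0$. This form is closed and restricts to zero on $N$.

Since $\omega|_D=0$ for every component $D$ of $E$, we have $\theta\wedge\omega\in A^{\rho+1}(M)$. This form restricts to zero, so it is zero by (2). Therefore $\theta$ is an $\mathcal O$-combination of the $\tau_i$.

Lemma 5.1 gives $\theta=0$. Thus $\theta_E$ is regular on $M$, which means that $E=0$. ∎

**Lemma 5.3 (Existence).** *Let $W$ be an irreducible hypersurface of $N$ with $\operatorname{rk}W\le\rho-2$. There is a divisor $\widetilde W$ on $M$ with $\widetilde W|_N=W$, all of whose components have rank at most $\operatorname{rk}W$.*

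*Proof.* Put $e=\operatorname{rk}W+1$, so that $1\le e\le\rho-1$. Let $q$ be an irreducible polynomial on $U$ defining $W$. Throughout the proof, $S$ ranges over the $e$-subsets of $[\rho]$.

Since $\tau_S|_W=0$, the form $\operatorname{dlog}q\wedge\tau_S$ lies in $A^{e+1}(N)$. Let $\theta_S\in A^{e+1}(M)$ be its lift.

**Step 1: Dividing by $\tau_S$.** Restriction is injective in degree $e+2$. So $\theta_S\wedge\tau_i=0$ for $i\in S$, because this holds on $N$. Hence $\theta_S=\vartheta_S\wedge\tau_S$ for some 1-form $\vartheta_S$ over $\mathcal O$.

Suppose that $S$ and $S'$ differ by one exchange. Then $\vartheta_S\wedge\tau_{S\cup S'}$ and $\vartheta_{S'}\wedge\tau_{S\cup S'}$ lie in $A^{e+2}(M)$, and both restrict to $\operatorname{dlog}q\wedge\tau_{S\cup S'}$. So they are equal. Thus $\vartheta_S$ and $\vartheta_{S'}$ have the same coefficient at every basis form outside $\{\tau_i:i\in S\cup S'\}$.

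Fix a basis form. Since $e<\rho$, the sets $S$ that avoid it form a nonempty family, and this family is connected under exchanges. So all these $\vartheta_S$ have the same coefficient at that basis form. These common coefficients define a 1-form $\theta$ over $\mathcal O$ with
$$\theta\wedge\tau_S=\theta_S\quad\text{for all }S.$$
On $N$, the form $\theta|_N-\operatorname{dlog}q$ lies in the span of $\{\tau_i|_N:i\in S\}$ for every $S$. These spans have zero intersection, so $\theta|_N=\operatorname{dlog}q$.

**Step 2: The form $\theta$ is closed.** The forms $\theta_S$ and $\tau_S$ are closed, so $d\theta\wedge\tau_S=0$ for all $S$.

Consider a term of $d\theta$ that involves a basis form other than the $\tau_i$. It involves at most one $\tau_i$, so some $S$ avoids it, and its coefficient must vanish. Hence $d\theta$ is an $\mathcal O$-combination of the forms $\tau_i\wedge\tau_j$. It is closed and restricts to zero on $N$. By Lemma 5.1, $d\theta=0$.

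**Step 3: Taking residues.** Write $\theta=\sum c_D\operatorname{dlog}p_D+dg$, as in Fact 2.4. No polar hypersurface contains $N$, since $\theta$ is defined over $\mathcal O$. Let $\widetilde W=\sum c_DD$, summed over those $D$ that meet $M$. Comparing residues in $\theta|_N=\operatorname{dlog}q$ gives $\widetilde W|_N=W$.

Let $D$ be a component of $\widetilde W$. Remove from $M$ the other polar hypersurfaces and the singular locus of $D$, and let $D^\circ$ be what remains of $D$. The form $\theta\wedge\tau_S=\theta_S$ is regular along $D^\circ$, so its residue in $H^e(D^\circ)$ is zero.

On the other hand, $dg\wedge\tau_S$ is exact, so this residue equals $c_D[\tau_S|_{D^\circ}]$. Logarithmic forms inject into cohomology, and $c_D\neq0$. Hence $\tau_S|_D=0$ for all $S$, that is, $\operatorname{rk}D<e$. ∎

**Lemma 5.4 (Support).** *In Lemma 5.3, suppose that $W\subseteq V(G)$, where $G=\phi\circ\Phi$ for a polynomial $\phi$. Then $\widetilde W$ is supported in $V(G)$.*

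*Proof.* Write $\widetilde W=E_1+E_2$, where $E_1$ is supported in $V(G)$ and no component of $E_2$ lies in $V(G)$. Suppose that $E_2\ne0$. Let $r_0\le\rho-2$ be the largest rank of a component of $E_2$.

We have $E_2|_N=W-E_1|_N$. So each component $W'$ of $E_2|_N$ lies in $D\cap V(G)$ for some component $D$ of $E_2$. The polynomial $\phi$ does not vanish identically on the irreducible set $\overline{\Phi(D)}$. Hence $\operatorname{rk}W'<r_0$.

Lifting every such $W'$ by Lemma 5.3 gives a divisor $E'$ with $E'|_N=E_2|_N$, whose components have rank less than $r_0$. Lemma 5.2 gives $E_2=E'$. This contradicts the choice of $r_0$. ∎

### 5.2 Arbitrarily many factors

Apply (3) to the tuple of units that defines $G_\beta$. It shows that $G_\beta|_N\ne0$. Moreover, the components of $V(G_\beta)$ in $M$ have rank less than $\rho$ for this tuple. So Lemma 5.2 gives the following statement.

$(\ast)$ *For each $\beta$, restriction to $N$ is injective on divisors supported in $V(G_\beta)$.*

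We now remove the restriction to a single $\beta$.

**Proposition 5.5.** *Let $E$ be a divisor on $M$ supported in $\bigcup_\beta V(G_\beta)$. If $E|_N=0$, then $E=0$.*

*Proof.* The *type* of a component $D$ of $E$ is the nonempty set $I(D)=\{\beta:D\subseteq V(G_\beta)\}$. Call an irreducible hypersurface $W$ of $N$ *shared* if it lies in two components of $E$ of different types.

**Shared hypersurfaces have canonical lifts.** Let $W$ lie in components $D$ and $D'$ of different types. After swapping them if necessary, choose $\gamma\in I(D)\setminus I(D')$ and $\gamma'\in I(D')$. Let $\beta$ be any index with $W\subseteq V(G_\beta)$.

Let $\Phi$ consist of the units that define $G_\gamma$, $G_{\gamma'}$ and $G_\beta$. Then $\rho\le3k$. Since $G_{\gamma'}$ is nonzero and vanishes on $D'$, we have $\operatorname{rk}D'\le\rho-1$. Since $G_\gamma$ vanishes on $W$ but not on $D'$, we have $\operatorname{rk}W\le\rho-2$.

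By Lemmas 5.3 and 5.4, $W$ has a lift $\widetilde W$ supported in both $V(G_\gamma)$ and $V(G_\beta)$. By $(\ast)$ for $\gamma$, this lift does not depend on $\beta$. We have therefore found one divisor $\widetilde W$ that restricts to $W$ and is supported in *every* $V(G_\beta)$ containing $W$.

**Splitting by type.** Write $E=\sum_IE_I$, where $E_I$ collects the components of type $I$. Since $E_I|_N=-\sum_{I'\neq I}E_{I'}|_N$, every component of $E_I|_N$ is shared. So we can write
$$E_I|_N=\sum_{W\text{ shared}}a_{I,W}\,W,\qquad\text{where }\sum_Ia_{I,W}=0\text{ for each }W.$$

Fix $\beta\in I$. Every $W$ with $a_{I,W}\neq0$ lies in $V(G_\beta)$. Hence $E_I$ and $\sum_Wa_{I,W}\widetilde W$ are both supported in $V(G_\beta)$, and they have the same restriction. By $(\ast)$ they are equal. Summing over the types gives
$$E=\sum_W\Big(\sum_Ia_{I,W}\Big)\widetilde W=0.\qquad∎$$

*Proof of Theorem 1.2.* We have seen that $G_\beta|_N\neq0$. Since $N\subseteq\operatorname{Im}\mathcal G_m$, each $G_\beta\circ\mathcal G_m$ is nonzero. The implication from right to left is then clear.

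Conversely, let $f=\prod G_\beta^{e_\beta}$, and suppose that $f\circ\mathcal G_m=\lambda$. Then $f|_N=\lambda\neq0$, so the divisor of $f$ on $M$ restricts to zero on $N$. By Proposition 5.5, $f$ is a unit on $M$.

Thus $\operatorname{dlog}f\in A^1(M)$, and this form restricts to zero. By (2), $f$ is constant. Its value on $N$ is $\lambda$. ∎

*Proof of Theorem 1.1.* Let $F=P-P'\neq0$. If one of $P,P'$ is zero, then $F\circ\mathcal G_m\ne0$ by the first part of Theorem 1.2. Otherwise $P/P'\ne1$, and the second part gives $F\circ\mathcal G_m\neq0$.

The polynomial $F\circ\mathcal G_m$ has $2m$ variables and individual degrees at most $nd$. So it has a non-root in $\{0,\dots,nd\}^{2m}$. The image of this grid under $\mathcal G_m$ is the required hitting set, and its points are rational vectors of polynomial bit size. A size-$s$ circuit of the stated depth-8 shape has degree at most $\delta s^3$. ∎

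### 5.3 Algorithm

The topology is used only in the analysis.

> **Input:** blackbox access to $F=P-P'$ of degree at most $d$, with $P,P'\in\Pi\mathcal C_2$.
>
> 1. Compute $m$ from (1).
> 2. Evaluate $F(\mathcal G_m(a))$ for all $a\in\{0,\dots,nd\}^{2m}$.
> 3. Output "zero" if all the values vanish, and "nonzero" otherwise.

Over $\mathbb Q$, the same generator finds all multiplicative relations among given nonzero $G_1,\dots,G_t\in\mathcal C_2$ of polynomial degree, in deterministic polynomial time. First interpolate the constant-variate polynomials $G_\beta\circ\mathcal G_m$. Then compute a coprime basis by taking gcds, and find the integer kernel of the matrix of exponents. By Theorem 1.2, this kernel is the lattice of all $e$ for which $\prod G_\beta^{e_\beta}$ is constant.

## 6 Conclusion

We have shown that a generator with constant seed length passes through three nested layers of unbounded products, when the topmost sum has fanin two. The following questions remain open here.

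1. **Does Theorem 1.3 hold with coefficients in every rank-one local system on $M$?** Section 4 takes a statement with twisted coefficients and returns one with constant coefficients. Lemma 4.2 fills hypersurfaces back in, and this is impossible for a local system ramified along them. A twisted version would give arbitrary constant top fanin at depth 8. A twisted version at every layer would give all constant depths.
2. Does Theorem 1.1 hold in positive characteristic?
3. Can the exponent be made polynomial in both $k$ and $\delta$? The only large loss is the degree of the subresultants in Section 3.
4. Can the leaves be arbitrary sparse polynomials?
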